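\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\rpf}[2]{#1/\!\!/#2}

\title{Commensurated Subgroups of Lattices in Non-Archimedean Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Margulis--Zimmer conjecture for all irreducible lattices in semisimple $p$-adic groups of rank at least two: a commensurated subgroup is either finite or commensurable with one of the evident arithmetic subgroups. Property $(T)$ is not assumed. We prove the same in positive characteristic when every simple factor has rank at least two.

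These results come from a study of homomorphisms from the lattice to totally disconnected locally compact groups, to which we attach boundary maps with values in contraction subgroups.
\end{abstract}

\maketitle

\section{Introduction}

By the Normal Subgroup Theorem of Margulis \cite{Mar91}, a normal subgroup of an irreducible higher-rank lattice is finite or has finite index. In the late 1970s Margulis and Zimmer asked what becomes of this statement when the subgroup is only required to be commensurable with its conjugates. New examples appear, since an $S$-arithmetic group $\bG(\cO_S)$ commensurates $\bG(\cO_T)$ for every $T\subseteq S$. The Margulis--Zimmer conjecture, in the formulation of Shalom and Willis \cite{SW13}, is that in higher rank these are the only infinite examples up to commensurability.

Venkataramana \cite{Ven87} proved the conjecture for $\bG(\mathbb Z)$ when $\bG$ has $\mathbb Q$-rank at least two. Shalom and Willis \cite{SW13} proved it for Chevalley groups over number fields, with some exceptions for $\mathrm{SL}_2$. Recently Shalom, Venkataramana and Willis \cite{SVW26} treated all non-uniform irreducible lattices in real groups of higher rank. They also state the result for Chevalley groups of rank at least two over function fields when $S$ is a single place.

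All of these arguments use unipotent elements of the lattice, and Caprace and Monod \cite[Problem 7.1]{CM18} stress the lack of any uniform example. The related results that do apply to uniform lattices assume more about the subgroup: that it is normal in a smaller lattice \cite{FMvL24}, or that it is finitely generated \cite{LBR26}. A conditional result appears in \cite{BFMvL}.

We prove the conjecture for lattices in $p$-adic groups. These are the $S$-arithmetic groups for which $\bG$ is compact at every archimedean place, and all of them are uniform. Our starting point is the method of Creutz and Peterson \cite{CP17}, which builds on \cite{CS14}. They regard a lattice in a product with a totally disconnected factor as a dense commensurator of a lattice in the remaining factors. They use density to enlarge the group under which a boundary map is equivariant, and they transfer the problem to the relative profinite completion. In their applications the completion is a known algebraic group. Here it is the unknown, and we study it through a boundary map into its space of closed subgroups.

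\subsection{Main Results}

For a set $T$ of non-archimedean places of a global field, $\cO_T$ denotes the ring of elements integral at every non-archimedean place outside $T$.

\begin{theorem*}[Theorem \ref{T:main}]
Let $\bG$ be an absolutely almost simple simply connected group over a global field $K$. Let $S$ be a finite or infinite set of non-archimedean places with $\sum_{v\in S}\mathrm{rank}_{K_v}\bG\geq 2$. Assume one of the following:
\begin{itemize}
\item[(NF)] $K$ is a number field and $\bG(K_v)$ is compact for every archimedean $v$;
\item[(FF)] $K$ is a function field and $\mathrm{rank}_{K_v}\bG\neq1$ for every $v\in S$.
\end{itemize}
Let $\Gamma<\bG(K)$ be commensurable with $\bG(\cO_S)$.

Then every commensurated subgroup of $\Gamma$ is either finite or commensurable with $\bG(\cO_T)$ for some $T\subseteq S$.
\end{theorem*}

For example, let $p$ and $q$ be distinct odd primes. Then $\mathrm{SO}_3(\mathbb Z[1/pq])$, a lattice in a product of two trees, has exactly three commensurability classes of infinite commensurated subgroups. For a single simple factor we obtain:

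\begin{corollary*}[Corollary \ref{C:simple}]
Let $\Gamma$ be a lattice in a simple algebraic group of rank at least two over a non-archimedean local field of any characteristic. Then every commensurated subgroup of $\Gamma$ is finite or has finite index. Every homomorphism from $\Gamma$ to a totally disconnected locally compact group has discrete or relatively compact image.
\end{corollary*}

We do not treat groups that are noncompact at an archimedean place, nor places of rank one in positive characteristic.

\subsection{Contraction Subgroups and Drift}

Let $\Lambda$ be commensurated by a lattice $\Gamma<G$. The function $\log[\Lambda:\Lambda\cap\gamma\Lambda\gamma^{-1}]$ is a length function on $\Gamma$. Its typical rate of growth in each direction of an apartment defines a seminorm, which we call the drift. In Section \ref{S:contraction} we realize the drift as the rate at which volume changes in an equivariant family of closed subgroups of the completion. This is a random version of the description of the scale of an automorphism due to Willis \cite{Wil94} and Baumgartner and Willis \cite{BW04}. The index computation is modelled on the classical calculus of conditional entropy.

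The central result is:

\begin{theorem*}[Theorem \ref{T:zero}]
If $\Lambda$ is unbounded in every simple factor of $G$ then its drift is zero.
\end{theorem*}

An element of $\Lambda$ is a shortcut: it moves far in $G$ and has length zero. A typical geodesic meets long shortcuts very rarely. In higher rank, however, a singular geodesic has a tree of parallels, and one may move through this tree in search of shortcuts. Symmetry under the Weyl group shows that, in a well-chosen direction, the search for one given shortcut costs essentially no more than the shortcut saves. Since $\Lambda$ supplies exponentially many shortcuts, there is a net saving. This contradicts the lower bound on lengths that comes from the contraction subgroups. The search is carried out by the second moment method, as for percolation on trees \cite{Lyo92}.

Once the drift vanishes, property $(T)$ for one factor quickly shows that $\Lambda$ has finite index. When all factors have rank one we adapt an idea of Machado and Yifrach \cite{MY26}, who use the spectral gap of a stabilizer to transfer almost invariance from one factor to another. In our setting the vectors are not fixed by $\Lambda$. We compensate by comparing dimensions of representations, in the spirit of Sarnak and Xue \cite{SX91}. This is done in Section \ref{S:unbounded}.

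\subsection{Lattices as Commensurators}

It remains to consider a subgroup $\Lambda$ which is unbounded in only one factor, of rank one. Then $\Lambda$ lies in a tree lattice of which $\Gamma$ is a dense commensurator, and the completion maps onto a second factor of $G$. Following \cite{CP17}, we use density to show that the boundary map is equivariant under the whole completion. This splits the completion modulo a locally elliptic normal subgroup, and the splitting reduces the problem to the previous case. This is done in Section \ref{S:comm}.

\section{Preliminaries}

\subsection{Arithmetic Groups and Commensuration}\label{S:setup}

A subgroup $\Lambda<\Gamma$ is \textbf{commensurated}, written $\Lambda<_c\Gamma$, if $[\Lambda:\Lambda\cap\gamma\Lambda\gamma^{-1}]<\infty$ for all $\gamma\in\Gamma$.

Until Section \ref{S:final}, we let $K$, $\bG$, $S$ and $\Gamma$ be as in the main theorem, \emph{with $S$ finite and $\bG$ isotropic at every $v\in S$}. Put $G_v=\bG(K_v)$ and $G=\prod_{v\in S}G_v$. For $v\in S$ we write $G=G_v\times G^v$ and $g=(g_v,g^v)$. We use the following standard facts; see \cite{Mar91} and \cite{Pra82}.
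\begin{itemize}
\item $\Gamma$ is a finitely generated lattice in $G$ and is Zariski dense in $\bG$. In case (NF) it is cocompact.
\item $\Gamma$ has dense projection to each $G^v$ (strong approximation).
\item Every normal subgroup of $\Gamma$ is central or of finite index. In particular, a finite index subgroup of $\Gamma$ has no nonzero homomorphism to $\mathbb R$.
\item Proper normal subgroups of $G_v$ are central, and proper open subgroups are compact.
\end{itemize}
Let $X=\Gamma\backslash G$, with its invariant probability measure $\mu$. The letters $C$ and $c$ denote positive constants whose values may change from line to line.

\begin{lemma}\label{L:basic}
Let $\Lambda<_c\Gamma$ be infinite and let $v\in S$.
\begin{enumerate}
\item[(i)] $\Lambda$ is Zariski dense in $\bG$.
\item[(ii)] If $\Lambda$ is unbounded in $G_v$ and $O<G_v$ is compact open, then there is a finite set $\Sigma\subseteq\Lambda$ such that $\Sigma^n$ has at least $e^{cn}$ images in $G_v/O$ for all large $n$.
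\item[(iii)] In case \emph{(NF)}, if $|S|\geq2$ and $\Lambda$ is bounded in $G_v$, then its closure in $G_v$ is open.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The identity component of the Zariski closure of $\Lambda$ is nontrivial and is normalized by $\Gamma$, hence by $\bG$.

(ii) If not, every finite subset of $\Lambda$ has F\o lner sets in $G_v/O$. Averaging the translates of an $O$-invariant measure over these sets and passing to a limit gives a $\Lambda$-invariant probability measure on any compact $G_v$-space. Apply this to the projective space of a nontrivial absolutely irreducible representation of $\bG$ over a finite extension of $K_v$. Since $\Lambda$ is unbounded, Furstenberg's lemma \cite{Fur76} shows that the measure is carried by two proper subspaces. Among the subspaces of least dimension with positive measure, those of largest measure form a finite $\Lambda$-invariant set. This contradicts (i).

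(iii) The closure is an infinite compact $p$-adic Lie group. Its Lie algebra is normalized by $\Gamma$, which is dense in $G_v$. It is therefore a nonzero ideal of the simple $\mathbb Q_p$-Lie algebra of $G_v$.
\end{proof}

\subsection{Totally Disconnected Groups}\label{S:tdlc}

For $\Lambda<_c\Gamma$, the \textbf{relative profinite completion} $\rpf{\Gamma}{\Lambda}$ is the closure of the image of $\Gamma$ in $\mathrm{Sym}(\Gamma/\Lambda)$. It is a second countable totally disconnected locally compact group. The closure $U$ of the image of $\Lambda$ is compact and open, and its preimage in $\Gamma$ is $\Lambda$ \cite[Section 3]{SW13}.

Let $H$ be any second countable totally disconnected locally compact group. For a compact subgroup $V$ and a compact open subgroup $V'$ put
\[
I(V,V')=\log[V:V\cap V'].
\]
This is increasing in $V$, satisfies the triangle inequality, and obeys the chain rule
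\begin{equation}\label{E:chain}
I(V,V'\cap V'')=I(V,V')+I(V\cap V',V'').
\end{equation}
Let $\Sub(H)$ be the compact metrizable space of closed subgroups, with the Chabauty topology. For $Q\in\Sub(H)$ and compact open subgroups $V,V'$ put
\[
b_Q(V,V')=\log\frac{\mathrm{Haar}_Q(Q\cap V')}{\mathrm{Haar}_Q(Q\cap V)}=I(Q\cap V',V)-I(Q\cap V,V').
\]
Then $b_Q(V,V'')=b_Q(V,V')+b_Q(V',V'')$ and $-I(V,V')\leq b_Q(V,V')\leq I(V',V)$.

The function $Q\mapsto b_Q(V,V')$ is locally constant, because it depends only on which cosets of $V\cap V'$ in $V\cup V'$ meet $Q$. In particular it passes to the limit along decreasing intersections and along closures of increasing unions.

A locally compact group is \textbf{locally elliptic} if every compact subset lies in a compact subgroup. This class is stable under closed subgroups and extensions. Every locally compact group has a largest closed normal locally elliptic subgroup, its \textbf{locally elliptic radical}, and the quotient by it has trivial radical \cite[Section 4.D]{CH16}.

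\begin{lemma}\label{L:elliptic}
The closure $Q$ of an increasing union of compact subgroups $W_n<H$ is locally elliptic.
\end{lemma}
\begin{proof}
Let $V<Q$ be compact open and let $B=VBV$ be a symmetric compact subset of $Q$. By density $B=\Sigma V$ for a finite subset $\Sigma$ of some $W_n$. Since $V\Sigma\subseteq \Sigma V$, we get $B^k\subseteq W_nV$ for all $k$.
\end{proof}

\subsection{The Structure of the Ambient Group}

For each $v$ embed $\bG$ in $\mathrm{GL}_N$ over $K_v$ so that a maximal split torus is diagonal. Put $|g|=\max_v\log\max(\|g_v\|,\|g_v^{-1}\|)$. This is a proper length function whose balls have at most exponential volume.

Let $A_v$ be the group of values of the cocharacters of the torus at a fixed uniformizer. Then $A=\prod_v A_v$ is a lattice in the vector space $\fa=A\otimes\mathbb R=\bigoplus_v\fa_v$, and $\dim\fa\geq2$. We regard a root as a linear form on $\fa$ by taking the logarithm of its normalized absolute value. Fix positive roots, and let $A^+$ be the set of dominant elements of $A$. By the Cartan decomposition, $G=BA^+B$ for a compact set $B$.

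Let $\delta$ be the sum of the positive roots, counted with multiplicity. For a simple root $\alpha$ we use the following notation:
\begin{itemize}
\item $\delta_\alpha$ is the part of the sum $\delta$ which is proportional to $\alpha$;
\item $w_\alpha$ is the reflection in $\alpha$;
\item $s_\alpha\in A$ is given by the coroot, so that $\alpha(s_\alpha)>0$ and $\delta(s_\alpha)=\delta_\alpha(s_\alpha)$.
\end{itemize}

For $j\geq0$ let $J_j<G$ be the principal congruence subgroup of level $j$, and put $J=J_1$. These groups are normal in $J_0$. We have $[J_0:J_j]\leq e^{Cj}$, and $gJ_{j'}g^{-1}\subseteq J_j$ whenever $j'\geq j+C|g|$.

For $j\geq1$ there is the Iwahori factorization $J_j=J_j^-J_j^+$. Here $J_j^+$ is the intersection of $J_j$ with the positive minimal parabolic subgroup, and $J_j^-$ is its intersection with the opposite unipotent radical. For $m\in A^+$,
\[
m^{-1}J_j^+m\subseteq J_j^+,\qquad mJ_j^-m^{-1}\subseteq J_j^-,\qquad [J:J\cap mJm^{-1}]=e^{\delta(m)}.
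\]

\subsection{Mixing}

We quote three results.

First, the Howe--Moore theorem \cite{HM79}: in a unitary representation of $G$ with no $G_v$-invariant vectors, matrix coefficients tend to zero as $g_v\to\infty$, uniformly in $g^v$.

Second, suppose a unitary representation of $G_v$ has no almost invariant vectors. Then there are $C,\kappa>0$ such that
\begin{equation}\label{E:decay}
|\langle g\varphi,\psi\rangle|\leq Ce^{Cj-\kappa|g|}\|\varphi\|\|\psi\|
\end{equation}
for all $g\in G_v$, all $j$, and all vectors $\varphi,\psi$ fixed by $J_j\cap G_v$. See \cite{CHH88} and \cite[Chapter 5]{GN10}.

Third, no $G_v$ has almost invariant vectors in $L^2_0(X)$. By strong approximation $G_v$ is ergodic on $X$, so in rank at least two this follows from property $(T)$. In case (NF) it is a theorem of Clozel \cite{Clo03} for congruence subgroups, and it passes to commensurable lattices by \cite[Lemma 3.1]{KM99}.

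By considering the largest coordinate of $g$, we see that \eqref{E:decay} holds in $L^2_0(X)$ for all $g\in G$ and all $J_j$-invariant vectors.

\begin{definition}
A measurable subset of $X$ is a \textbf{past set} if it is $J^-$-invariant, and a \textbf{future set} if it is $J^+$-invariant.
\end{definition}

Let $m\in A^+$. If $Y$ is a past set then so is $Ym$, and if $Y$ is a future set then so is $Ym^{-1}$. If $E$ is invariant under $J\cap mJm^{-1}$, then $E$ is a future set and $Em$ is a past set.

\begin{lemma}\label{L:markov}
\begin{enumerate}
\item[(i)] A past set and a future set are independent for the normalized measure on any $J$-orbit in $X$.
\item[(ii)] If $Y_0,\dots,Y_{r-1}\subseteq X$ are $J_j$-invariant, $j\geq1$, and $m\in A^+$, then
\[
\Big|\mu\Big(\bigcap_iY_im^{-i}\Big)-\prod_i\mu(Y_i)\Big|\leq rCe^{Cj-\kappa|m|}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Since $J=J^-J^+$, the map $J\to J/J^-\times J/J^+$ is onto. It is equivariant, so it sends Haar measure to the product measure.

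(ii) The set $Y=\bigcap_{i\geq1}Y_im^{1-i}$ is $J_j^+$-invariant and $Y_0m$ is $J_j^-$-invariant. So in computing $\mu(Y_0m\cap Y)$ we may replace $1_Y$ by its average over $J_j^-$, which equals its average over $J_j$. Now apply \eqref{E:decay} and induct on $r$.
\end{proof}

\section{Contraction Subgroups}\label{S:contraction}

In this section $\Gamma\to H$ is a homomorphism with dense image into a second countable totally disconnected locally compact group, and $U<H$ is a compact open subgroup. We omit the homomorphism from the notation. The modular function of $H$ is trivial on $\Gamma$, so $H$ is unimodular.

\subsection{The Drift}

For $x\in X$ let $h(x)=\min\{|g|:x=\Gamma g\}$. Then $h\in L^2(X)$, and the word length of $\gamma\in\Gamma$ is at most $C(1+|\gamma|)$. Both statements are clear for cocompact lattices. In case (FF) they are proved in \cite[Section 5]{dlS19} and \cite{LMR00} respectively.

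We choose a fundamental domain containing $e$ as follows. In each double coset $\Gamma gJ_0$ take $g$ of least length. For $j=\lceil C(1+|g|)\rceil$ the finite group $\Gamma\cap gJ_0g^{-1}$ acts freely on $gJ_0/J_j$, and we keep one coset from each orbit. This gives an equivariant map $\gamma:G\to\Gamma$ with $\gamma(e)=e$ and $|\gamma(g)^{-1}g|=h(\Gamma g)$. Put
\[
U_g=\gamma(g)U\gamma(g)^{-1},\qquad d(g,g')=I(U_g,U_{g'}).
\]
By unimodularity $d$ is symmetric, so it is a $\Gamma$-invariant pseudometric on $G$. For $x=\Gamma g$ and $p\in G$,
\begin{gather}
d(g,gp)\leq C(1+|p|+h(x)),\label{E:integrable}\\
U_{gk}=U_g\quad\text{if $k\in J_j$ and $j\geq C(1+h(x))$}.\label{E:local}
\end{gather}
It is convenient to also have the smoothed version
\[
D(x,p)=\sup_{k,k'\in J_0}d(gk,gpk').
\]
It satisfies $D(x,pp')\leq D(x,p)+D(xp,p')$, and it exceeds $d(g,gp)$ by at most $C(1+h(x)+h(xp))$. The function $D(\cdot,p)$ is invariant under $J\cap pJp^{-1}$.

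\begin{definition}
The \textbf{drift} of $m\in A$ is $\ell(m)=\lim_n\frac1n\int D(x,m^n)\,d\mu(x)$.
\end{definition}

\begin{proposition}\label{P:drift}
The drift extends to a seminorm on $\fa$ which is invariant under the Weyl group. Moreover $\|D(\cdot,m)-\ell(m)\|_{L^1}=o(|m|)$ as $m\to\infty$ in $A$.
\end{proposition}
\begin{proof}
The function $p\mapsto\int D(x,p)\,d\mu$ is symmetric, subadditive and $O(1+|p|)$ on $G$. This gives the first claim.

For powers of a fixed $m\neq e$, the second claim is Kingman's theorem, since $m$ is ergodic on $X$. In general, given $\epsilon>0$, there is a finite subset of $A$ such that every large $m$ is within $\epsilon|m|$ of a power of one of its elements. The claim now follows from \eqref{E:integrable}.
\end{proof}

\subsection{The Boundary Map}

Fix $a\in A^+$ with $a\neq e$. Let $L$ be its centralizer in $G$, let $N=\{u:a^{-n}ua^n\to e\}$, and let $P=LN$.

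\begin{theorem}\label{T:Q}
There is a measurable map $Q:G\to\Sub(H)$ such that:
\begin{enumerate}
\item[(i)] $Q(\gamma g)=\gamma Q(g)\gamma^{-1}$ for $\gamma\in\Gamma$;
\item[(ii)] for each $p\in P$, $Q(gp)=Q(g)$ for almost every $g$;
\item[(iii)] every $Q(g)$ is locally elliptic;
\item[(iv)] $\int_Xb_{Q(g)}(U_g,U_{ga})\,d\mu(\Gamma g)=\ell(a)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Fix a countable dense subgroup $L_0<L$. For a nonempty finite set $E\subseteq L_0$ and $g\in G$ put
\[
V_n=\bigcap_{z\in E}U_{ga^nz},\qquad W_n=\bigcap_{k\geq n}V_k,\qquad Q_E(g)=\overline{\bigcup_nW_n}.
\]
The groups $Q_E(g)$ decrease as $E$ increases. Define $Q(g)=\bigcap_EQ_E(g)$. This is an iterated pointwise limit of measurable maps, so it is measurable. Property (i) is clear and (iii) follows from Lemma \ref{L:elliptic}.

We prove (ii). For $z\in L_0$ we have $Q_E(gz)=Q_{zE}(g)$, so $Q(gz)=Q(g)$. Translation is continuous for local convergence in measure, so (ii) holds for all $p\in L$. For $u\in N$, the elements $a^{-n}ua^n$ tend to $e$ exponentially fast, while $h(\Gamma ga^n)=o(n)$ almost everywhere. By \eqref{E:local}, for almost every $g$ and each $z$ we get $U_{gua^nz}=U_{ga^nz}$ for all large $n$. This proves (ii) for $p\in N$.

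For (iv), it is enough by dominated convergence to prove the formula for each $Q_E$. Since $Q_E(ga)=Q_E(g)$, the functions $b_{Q_E}(U_g,U_{ga})$ and $b_{Q_E}(V_0,V_1)$ differ by the coboundary of an integrable function. Put $\iota_n=\int I(W_n,V_0)\,d\mu$. We have $b_{W_n}(V_0,V_1)=I(W_n,V_0)-I(W_n,V_1)$. By invariance of $\mu$ and dominated convergence,
\[
\int b_{Q_E}(V_0,V_1)\,d\mu=\lim_n(\iota_n-\iota_{n-1})=\lim_n\frac{\iota_n}{n}.
\]
On the other hand $\frac1n\int I(V_n,V_0)\,d\mu\to\ell(a)$. So it remains to compare $I(V_n,V_0)$ with $I(W_n,V_0)$.

Write $V_{[k,l]}=V_k\cap\dots\cap V_l$. By \eqref{E:chain} and monotonicity,
\begin{align*}
0\leq I(V_n,V_0)-I(W_n,V_0)&\leq I(V_n,V_{[0,n-1]})-I(W_n,V_{[0,n-1]})\\
&=\sum_{k=0}^{n-1}\big(I(V_{[k+1,n]},V_k)-I(W_{k+1},V_k)\big).
\end{align*}
The integral of the last sum is $\epsilon_1+\dots+\epsilon_n$, where
\[
\epsilon_l=\int\big(I(V_{[1,l]},V_0)-I(W_1,V_0)\big)\,d\mu .
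\]
The compact groups $V_{[1,l]}$ decrease to $W_1$. So the integrand is eventually zero at each point, and it is bounded by $I(V_1,V_0)$. Hence $\epsilon_l\to0$, and therefore $\iota_n/n\to\ell(a)$.
\end{proof}

\subsection{A Lower Bound for Lengths}

When $a$ is singular, the spectral gap of its centralizer untwists the volume cocycle of $Q$. This use of a commuting group is a familiar device in rigidity theory; compare \cite{Sha00}.

\begin{theorem}\label{T:potential}
Suppose that $\alpha(a)=0$ for a simple root $\alpha$. Then there is a linear form $\chi$ on $\fa$ with
\begin{equation}\label{E:chi}
\chi\leq\ell,\qquad\chi(a)=\ell(a),\qquad\chi(s_\alpha)=0,
\end{equation}
and a $(J\cap P)$-invariant function $F\in L^2(X)$, such that for all $m\in A$ and almost every $x$,
\begin{equation}\label{E:potential}
F(x)\geq F(xm)+\chi(m)-D(x,m).
\end{equation}
\end{theorem}
\begin{proof}
For $p\in P$ define $\eta(p)\in L^2(X)$ by $\eta(p)(\Gamma g)=b_{Q(g)}(U_g,U_{gp})$. By Theorem \ref{T:Q}(ii) this is a cocycle: $\eta(pp')=\eta(p)+p\eta(p')$. By \eqref{E:integrable} it is bounded on compact sets, and by \eqref{E:local} and dominated convergence it is continuous at $e$. So $\chi(p)=\int\eta(p)\,d\mu$ is a continuous homomorphism $P\to\mathbb R$.

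The restriction of $\chi$ to $A$ extends linearly to $\fa$. We have $\chi\leq\ell$ because $\eta(m)\leq D(\cdot,m)$, and $\chi(a)=\ell(a)$ by Theorem \ref{T:Q}(iv). Also $\chi(s_\alpha)=0$, because $s_\alpha$ is conjugate in $L$ to its inverse.

Put $\eta_0=\eta-\chi$, a cocycle with values in $L^2_0(X)$. For $z\in L$,
\[
(z-1)\eta_0(a^n)=(a^n-1)\eta_0(z).
\]
By \eqref{E:decay}, a tensor power of $L_0^2(X)$ is contained in a multiple of the regular representation of $G$. Since $L$ is not amenable, it has no almost invariant vectors in $L^2_0(X)$. The identity above then shows that $\eta_0(a^n)$ is bounded. Hence $\eta_0(a)=aF_0-F_0$ for some real $F_0\in L^2_0(X)$.

The cocycle $\eta_1(p)=\eta_0(p)-(pF_0-F_0)$ vanishes at $a$. For $z\in L$ the vector $\eta_1(z)$ is $a$-invariant, so it is zero. For $u\in N$ we have $\|\eta_1(u)\|=\|\eta_1(a^{-n}ua^n)\|\to0$. Thus $\eta_1=0$. So for each $p\in P$ and almost every $x=\Gamma g$,
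\[
F_0(xp)-F_0(x)+\chi(p)=\eta(p)(x)\leq d(g,gp).
\]
Apply this at the point $xk$ with $p=k^{-1}mk'$, where $k,k'\in J\cap P$, and integrate over $k$ and $k'$. This gives \eqref{E:potential} for $F(x)=\int_{J\cap P}F_0(xk)\,dk$.
\end{proof}

\section{Vanishing of the Drift}

In this section and the next, $\Lambda<_c\Gamma$, $H=\rpf{\Gamma}{\Lambda}$, and $U$ is the closure of $\Lambda$.

\begin{theorem}\label{T:zero}
If $\Lambda$ is unbounded in $G_v$ for every $v\in S$, then $\ell=0$.
\end{theorem}

We establish four propositions and then combine them. Assume throughout that $\Lambda$ is as in the theorem and, for a contradiction, that $\ell\neq0$.

\subsection{Choosing a Wall}

A \textbf{wall pair} $(\alpha,a)$ consists of a simple root $\alpha$ and an element $a\in A^+$ on which $\alpha$ vanishes and no other simple root does. Its \textbf{cost} is
\[
\theta(\alpha,a)=\frac{\ell'(a;s_\alpha)}{\delta(s_\alpha)},
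\]
where $\ell'(a;\cdot)$ is the one-sided directional derivative. The cost is nonnegative, because $\ell$ is convex and $w_\alpha$-invariant. Let $\theta_*$ be the infimum of the costs of all wall pairs.

\begin{proposition}\label{P:wall}
There is $c_1>0$ with the following property. Let $(\alpha,a)$ be a wall pair whose cost is close enough to $\theta_*$, and let $\chi$ satisfy \eqref{E:chi}. Then there is $v\in S$ such that for all $m\in A^+$,
\[
\chi(m)\geq\theta_*(\delta-\delta_\alpha)(m)\qquad\text{and}\qquad\chi(m)\geq c_1|m_v|.
\]
\end{proposition}
\begin{proof}
Let $\ell_0$ be the Weyl invariant norm which equals $\delta$ on the positive chamber. We claim that $\ell_1=\ell-\theta_*\ell_0$ is convex.

Let $y\in\fa$ be a dominant vector on which exactly one simple root $\beta$ vanishes. The function $\ell'(\cdot;s_\beta)$ is upper semicontinuous and homogeneous of degree zero, so $\ell'(y;s_\beta)\geq\theta_*\delta(s_\beta)$. Hence $\ell$ has a subgradient $\psi$ at $y$ with $\psi(s_\beta)\geq\theta_*\delta(s_\beta)$. Then $\psi\circ w_\beta$ is also a subgradient at $y$, while $\ell_0=\max(\delta,\delta\circ w_\beta)$ near $y$. We have
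\[
\psi-\psi\circ w_\beta=\frac{2\psi(s_\beta)}{\beta(s_\beta)}\,\beta,\qquad
\delta-\delta\circ w_\beta=\frac{2\delta(s_\beta)}{\beta(s_\beta)}\,\beta .
\]
So along any line through $y$, the derivative of $\ell$ jumps at $y$ by at least $\theta_*$ times the jump for $\ell_0$.

By Weyl invariance the same holds at every point lying on exactly one root hyperplane. Away from these hyperplanes $\ell_0$ is locally linear. Thus $\ell_1$ is convex on every line that meets the hyperplanes transversally and one at a time. Such lines are dense, and the claim follows.

By \eqref{E:chi}, $\chi$ is a $w_\alpha$-invariant subgradient of $\ell=\theta_*\ell_0+\ell_1$ at $a$. Write it as a sum of subgradients of the two terms and average each under $w_\alpha$. This gives
\[
\chi=\theta_*(\delta-\delta_\alpha)+\chi_1,
\]
where $\chi_1$ is a subgradient of $\ell_1$ at $a$ with $\chi_1(s_\alpha)=0$. For a simple root $\beta\neq\alpha$ we have $\ell_1(w_\beta a)=\ell_1(a)$ and $\beta(a)>0$, which forces $\chi_1(s_\beta)\geq0$. So $\chi_1$ is dominant, and hence nonnegative on $A^+$. This proves the first inequality. The same reasoning shows that $\chi$ is dominant.

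Next we check that $\ell(a)>0$. The kernel of $\ell$ is Weyl invariant, so if it contains $a$ then it contains every $\fa_v$ with $a_v\neq e$. In that case $\alpha$ is the simple root of a factor of rank one, and $\ell$ is a positive multiple of $|\alpha|$. Then $\theta_*=0$, while $\theta(\alpha,a)$ is a positive number independent of $a$. This is excluded once the cost is close to $\theta_*$.

It follows that $\chi$ has dual norm one on $\fa/\ker\ell$. So some restriction $\chi|_{\fa_v}$ has norm bounded below in terms of $\ell$ alone. In an irreducible root system, a nonzero dominant form is strictly positive on every nonzero dominant vector. Compactness now gives the second inequality.
\end{proof}

\subsection{Shortcuts}

\begin{proposition}\label{P:shortcuts}
There are $c_2,C_2>0$ and a finite set $X_0\subseteq X$ with the following property. For every $v\in S$ and every large $n$ there are $m\in A^+$ and $x_+,x_-\in X_0$ such that
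\[
|m_v|\geq c_2n,\qquad |m|\leq C_2n,\qquad\delta(m)\leq C_2n,
\]
and such that the set
\[
\cC=\{x\in x_+J:\ xm\in x_-J,\ D(x,m)\leq C_2\}
\]
has measure at least $e^{c_2n-\delta(m)}$.
\end{proposition}
\begin{proof}
Choose a finite set $B$ with $G=BJA^+JB^{-1}$, and let $X_0$ be its image in $X$. By Lemma \ref{L:basic}(ii) there are at least $e^{cn}$ elements $\lambda\in\Lambda$ with $|\lambda|\leq Cn$ and $|\lambda_v|\geq cn$. There are only polynomially many possible Cartan components. So, after decreasing $c$, at least $e^{cn}$ of these elements have the form
\[
\lambda=g_+k_\lambda mk'_\lambda g_-^{-1},\qquad k_\lambda,k'_\lambda\in J,
\]
with the same $m\in A^+$ and the same $g_\pm\in B$. Put $x_\pm=\Gamma g_\pm$.

Since $d(e,\lambda)=0$, the triangle inequality bounds $D(x_+k_\lambda,m)$ by a constant. Hence $\cC$ contains $x_+k_\lambda(J\cap mJm^{-1})$. The coset $k_\lambda(J\cap mJm^{-1})$ determines $\lambda$ up to the finite group $\Gamma\cap g_-Jg_-^{-1}$, and the map $J\to x_+J$ has fibers of bounded size. Therefore $\mu(\cC)\geq ce^{cn-\delta(m)}$.
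\end{proof}

The set $\cC$ is invariant under $J\cap mJm^{-1}$. So $\cC\subseteq x_+J$ is a future set and $\cC m\subseteq x_-J$ is a past set.

\subsection{Finding Shortcuts on Parallel Geodesics}

Fix a wall pair $(\alpha,a)$ and a place $v$. Let $V$ be the intersection of $J$ with the root group of $-\alpha$, equipped with its Haar probability measure. It commutes with $a$ and lies in $J\cap P$.

For large $n$ take $m$ and $\cC$ from Proposition \ref{P:shortcuts}. Let $s$ be the least nonnegative power of $s_\alpha$ with
\begin{equation}\label{E:s}
\delta(s)\geq(\delta-\delta_\alpha)(m)-c_2n.
\end{equation}
Then $|s|=O(n)$ and
\begin{equation}\label{E:supercritical}
e^{\delta_\alpha(ms)}\mu(\cC)\geq1.
\end{equation}
Given positive integers $C_3$, $r$ and $\tau$, put
\[
s_0=s_\alpha^{C_3n},\qquad b_0=s_0a^{\tau n},\qquad b=sa^{\tau n},
\]
and define
\[
\Omega=\{x\in X:\ xb_0(mb)^i\in\cC\text{ for }0\leq i<r\}.
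\]
Thus a point of $\Omega$ passes through $r$ shortcuts in succession. If $\tau$ is large then $b_0$ and $b$ lie in $A^+$, and we always assume this. Limits below are taken as $n\to\infty$ with $C_3$, $r$ and $\tau$ fixed.

\begin{proposition}\label{P:second}
There is a choice of $C_3$, independent of $r$, such that the following holds for every $r$ and all sufficiently large $\tau$. The set $\Omega$ has positive measure for large $n$, and uniformly over $V$-invariant measurable sets $Y\subseteq X$,
\[
\mu(Y)\geq(1-o(1))\,\mu(Y\mid\Omega)^2.
\]
\end{proposition}
\begin{proof}
Put $p_i=s_0(ms)^i$, so that $b_0(mb)^i=a^{(i+1)\tau n}p_i$. For $u\in V$ put $u_i=p_i^{-1}up_i$. Since $u$ commutes with $a$,
\[
\Omega\cap\Omega u^{-1}=\bigcap_{i<r}\big(\cC p_i^{-1}\cap\cC p_i^{-1}u^{-1}\big)a^{-(i+1)\tau n}.
\]
The sets in parentheses are $J_j$-invariant for some $j=O(n)$, with an implied constant independent of $\tau$. Also $\mu(\cC)\geq e^{-C_2n}$. So for large $\tau$, Lemma \ref{L:markov}(ii) gives, uniformly in $u$,
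\begin{equation}\label{E:pairs}
\mu(\Omega\cap\Omega u^{-1})=\prod_{i<r}\mu(\cC\cap\cC u_i^{-1})+o\big(\mu(\cC)^{2r}\big).
\end{equation}
Taking $u=e$ shows that $\mu(\Omega)=(1+o(1))\mu(\cC)^r$.

By \eqref{E:decay} there is $C_4$, independent of $r$ and $C_3$, such that
\[
\mu(\cC\cap\cC g^{-1})\leq(1+o(1))\mu(\cC)^2\qquad\text{whenever }|g|>C_4n.
\]
Balls in the root group have at most exponential volume, and conjugation by $p_i$ multiplies its Haar measure by $e^{-\delta_\alpha(p_i)}$. So there is $C_5$, also independent of $r$ and $C_3$, such that the set of $u\in V$ with $|u_i|\leq C_4n$ has measure at most
\[
e^{C_5n-\delta_\alpha(p_i)}\leq e^{C_5n-\delta(s_0)}\mu(\cC)^i .
\]
Here we used \eqref{E:supercritical}. Choose $C_3$ so that $C_3\delta(s_\alpha)\geq C_5+C_2+1$. The last quantity is then at most $e^{-n}\mu(\cC)^{i+1}$.

If $i$ is the largest index with $|u_i|\leq C_4n$, the product in \eqref{E:pairs} is at most $(1+o(1))\mu(\cC)^{2r-i-1}$. If there is no such index, it is at most $(1+o(1))\mu(\cC)^{2r}$. Hence the function $Z(x)=\int_V1_\Omega(xu)\,du$ satisfies
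\[
\|Z\|_2^2=\int_V\mu(\Omega\cap\Omega u^{-1})\,du\leq(1+o(1))(1+re^{-n})\mu(\cC)^{2r}=(1+o(1))\mu(\Omega)^2.
\]
If $Y$ is $V$-invariant then $\mu(Y\cap\Omega)=\int_YZ\,d\mu\leq\mu(Y)^{1/2}\|Z\|_2$, which proves the proposition.
\end{proof}

Although $\Omega$ is very small, the segments between the shortcuts remain typical. For $x\in\Omega$ let $y_i=xb_0(mb)^im$ be the endpoint of the $i$th shortcut.

\begin{proposition}\label{P:typical}
For large $n$, each of the following events has conditional probability at most $C\mu(E)$ given $\Omega$:
\begin{enumerate}
\item[(i)] $x\in E$, where $E$ is invariant under $J\cap b_0Jb_0^{-1}$;
\item[(ii)] $y_i\in E$, where $i<r-1$ and $E$ is invariant under $J\cap bJb^{-1}$;
\item[(iii)] $y_{r-1}\in E$, where $E$ is a future set.
\end{enumerate}
\end{proposition}
\begin{proof}
In (i), $Eb_0$ is a past set and $\Omega b_0$ is a future set contained in $x_+J$. In (iii), $\Omega b_0(mb)^{r-1}m$ is a past set contained in $x_-J$. Both claims follow from Lemma \ref{L:markov}(i).

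In (ii), we have $\Omega b_0(mb)^im=Y^-\cap Y^+b^{-1}$, where
\[
Y^-=\bigcap_{l=0}^{i}\cC m(bm)^l\subseteq x_-J,\qquad Y^+=\bigcap_{l=0}^{r-2-i}\cC(mb)^{-l}\subseteq x_+J .
\]
These are a past set and a future set respectively. Two applications of Lemma \ref{L:markov}(i) give
\[
\mu(Y^-\cap E\cap Y^+b^{-1})=\frac{\mu(Y^-)\mu(Y^+)}{\mu(x_-J)\mu(x_+J)}\,\mu(x_-J\cap E\cap x_+Jb^{-1}).
\]
Divide by the same identity for $E=X$. The conditional probability is then at most $\mu(E)/\mu(x_-J\cap x_+Jb^{-1})$, and the denominator is bounded below by mixing.
\end{proof}

\subsection{The Net Saving}

\begin{proof}[Proof of Theorem \ref{T:zero}]
Put $c_3=c_1c_2$ if $\theta_*=0$, and $c_3=\min(c_1,\theta_*)c_2$ otherwise. Choose a wall pair $(\alpha,a)$ to which Proposition \ref{P:wall} applies and whose cost satisfies $\theta\leq\theta_*+c_3/(3C_2)$. Take $\chi$ and $F$ from Theorem \ref{T:potential} and $v$ from Proposition \ref{P:wall}. Then take $m$, $\cC$ and $s$ as above.

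Write $t=(\delta-\delta_\alpha)(m)$, so that $0\leq t\leq C_2n$. We have $\chi(m)\geq\max(\theta_*t,c_1c_2n)$, and therefore
\[
\chi(m)-\theta_*\max(t-c_2n,0)\geq c_3n.
\]
By the minimality of $s$ in \eqref{E:s}, $\delta(s)=\max(t-c_2n,0)+O(1)$. Hence for large $n$,
\begin{equation}\label{E:gain}
\chi(m)-\theta\delta(s)\geq\tfrac12c_3n.
\end{equation}

Let $C_3$ be as in Proposition \ref{P:second} and put $C_6=C_3\ell(s_\alpha)$. Choose $r$ with $\frac12rc_3\geq C_6+5$. By \eqref{E:chi} we have $\chi(b_0)=\chi(b)=\tau n\,\ell(a)$. Choose $\tau$ so large that Proposition \ref{P:second} holds and
\[
\ell(b_0)\leq\chi(b_0)+C_6n,\qquad\ell(b)\leq\chi(b)+\theta\delta(s)+n/r .
\]
The first inequality is the triangle inequality. The second holds for large $\tau$ by the definition of $\theta$, since $|s|=O(n)$.

By Propositions \ref{P:drift} and \ref{P:typical}, with conditional probability $1-o(1)$ given $\Omega$ we have
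\[
D(x,b_0)\leq\ell(b_0)+n/r,\qquad D(y_i,b)\leq\ell(b)+n/r\quad(i<r-1),\qquad F(y_{r-1})\geq-n .
\]
For such $x$, apply \eqref{E:potential} along the successive steps $b_0,m,b,m,\dots,b,m$. Using \eqref{E:gain}, we get
\begin{align*}
F(x)&\geq-n-(C_6n+n/r)+r(\chi(m)-C_2)-(r-1)(\theta\delta(s)+2n/r)\\
&\geq(\tfrac12rc_3-C_6-3)n-rC_2\ \geq\ n
\end{align*}
for large $n$. The set $\{F\geq n\}$ is $V$-invariant, so by Proposition \ref{P:second} its measure tends to one. This is impossible, since $F$ is a fixed function in $L^2(X)$.
\end{proof}

\section{Subgroups Unbounded at Every Place}\label{S:unbounded}

\begin{theorem}\label{T:unbounded}
If $\Lambda<_c\Gamma$ is unbounded in $G_v$ for every $v\in S$, then $\Lambda$ has finite index in $\Gamma$.
\end{theorem}

We keep this hypothesis throughout the section. By Theorem \ref{T:zero}, Proposition \ref{P:drift} and the Cartan decomposition,
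\begin{equation}\label{E:sublinear}
\int D(x,g)\,d\mu(x)=o(|g|)\qquad\text{as $g\to\infty$ in $G$}.
\end{equation}

Give $U$ Haar measure one and let $H$ act unitarily on $L^2(H)$ by conjugation. Let $\Pi$ be the representation of $G$ induced from the restriction of this action to $\Gamma$. It consists of the $\Gamma$-equivariant maps $G\to L^2(H)$ that are square integrable over $X$, and $G$ acts by right translation. Define a $J$-invariant vector $\xi\in\Pi$ by
\[
\xi(g)=\int_J1_{U_{gk}}\,dk .
\]
We have $\langle1_{U_g},1_{U_{g'}}\rangle=e^{-d(g,g')}$. So Jensen's inequality and \eqref{E:sublinear} give
\begin{equation}\label{E:slow}
\langle g\xi,\xi\rangle\geq\exp\Big(-\int D(x,g)\,d\mu\Big)=e^{-o(|g|)}.
\end{equation}

\subsection{Factors of Rank One}

The two lemmas of this subsection are needed only when every factor has rank one. For them we assume case (NF) with $|S|\geq2$, and we fix $v\in S$.

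\begin{lemma}\label{L:nondiscrete}
There is a finitely generated subgroup $\Lambda_0<\Lambda$ whose closure in $G_v$ is an open uniform pro-$p$ subgroup $O$.
\end{lemma}
\begin{proof}
We first show that $\{\lambda\in\Lambda:\lambda_v\in J\}$ is infinite. Suppose not. Then at most $Ce^{Ct}$ elements of $\Lambda$ have $|\lambda_v|\leq t$.

There is a finite set $E\subseteq\Lambda$ with the following property: if $g,g'\in\bG$ and $g$ commutes with $fg'f^{-1}$ for all $f\in E$, then $g$ or $g'$ is central. Indeed this is true for $E=\Lambda$ by Zariski density, and $\bG\times\bG$ is Noetherian.

Fix $\epsilon>0$ and $a\in A^+$ with $a\neq e$ and $a_v=e$. By \eqref{E:sublinear}, for large $n$ at least half of the elements $k\in J$ satisfy $d(e,ka^n)\leq\epsilon n$. Since $\Gamma$ is cocompact, the corresponding elements $\gamma=\gamma(ka^n)$ take at least $ce^{n\delta(a)}$ values. They satisfy $|\gamma_v|\leq C$ and $[\Lambda:\Lambda\cap\gamma^{-1}\Lambda\gamma]\leq e^{\epsilon n}$.

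For each such $\gamma$, the group $\bigcap_{f\in E}f^{-1}(\Lambda\cap\gamma^{-1}\Lambda\gamma)f$ has index at most $e^{|E|\epsilon n}$ in $\Lambda$. By Lemma \ref{L:basic}(ii) and the pigeonhole principle, it contains a noncentral element $\lambda$ with $|\lambda|\leq C\epsilon n$. The elements $\lambda$ and $\gamma f\lambda f^{-1}\gamma^{-1}$, for $f\in E$, all lie in $\Lambda$ and have length at most $C\epsilon n$ in $G_v$. Together they determine $\gamma$ up to the center. Thus $ce^{n\delta(a)}\leq Ce^{C\epsilon n}$ with constants independent of $\epsilon$, which is false for small $\epsilon$.

So $\{\lambda\in\Lambda:\lambda_v\in J\}$ is an infinite commensurated subgroup of $\Gamma$. By Lemma \ref{L:basic}(iii) its closure contains an open uniform pro-$p$ subgroup $O$. The Frattini subgroup of $O$ is open, so finitely many elements of $\Lambda$ generate a dense subgroup of $O$.
\end{proof}

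Fix a finite symmetric generating set $\Sigma$ of $\Lambda_0$. We use the following theorem of Salehi Golsefidy \cite{SG17}. If $K$ is a number field and a finitely generated Zariski dense subgroup of $\bG(K)$ has compact closure $O$ in $G_v$, then it has no almost invariant vectors in $L^2_0(O)$.

\begin{lemma}\label{L:tensor}
Let $\sigma$ be an irreducible unitary representation of $O$.
\begin{enumerate}
\item[(i)] $\sigma$ is trivial on $J_j\cap G_v$ for some $j\leq C(1+\log\dim\sigma)$.
\item[(ii)] If $\rho$ is a unitary representation of $\Lambda_0$ with $4\dim\rho\leq\dim\sigma$, then every $t\in\sigma\otimes\rho$ satisfies $\sum_{\lambda\in\Sigma}\|\lambda t-t\|^2\geq c\|t\|^2$.
\end{enumerate}
The constants are independent of $\sigma$ and $\rho$.
\end{lemma}
\begin{proof}
(i) Since $O$ is pro-$p$, $\sigma$ is induced from a character of a subgroup of index $p^i=\dim\sigma$. That subgroup contains the normal subgroup $O^{p^i}$ of $p^i$th powers, so $\sigma$ is trivial on the commutator subgroup of $O^{p^i}$. The Lie algebra of $G_v$ is perfect, so this commutator subgroup contains $O^{p^{2i+C}}$.

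(ii) Regard a unit vector $t$ as an operator $\bar\rho\to\sigma$, and put $t'=(tt^*)^{1/2}$. This is a unit vector in $\sigma\otimes\bar\sigma$ of rank at most $\dim\rho$. Its component along the scalars has norm at most $(\dim\rho/\dim\sigma)^{1/2}\leq\frac12$. The orthogonal complement of the scalars has no $O$-invariant vectors. So the theorem just quoted gives $\|\lambda t'-t'\|\geq c$ for some $\lambda\in\Sigma$. Finally, the Powers--St\o rmer inequality gives $\|\lambda t'-t'\|^2\leq2\|\lambda t-t\|$.
\end{proof}

\subsection{Invariant Vectors}

\begin{proposition}\label{P:invariant}
For some $v\in S$, the vector $\xi$ is not orthogonal to the space $\Pi^{G_v}$ of $G_v$-invariant vectors.
\end{proposition}
\begin{proof}
If some $G_v$ has rank at least two, this follows from property $(T)$, \eqref{E:decay} and \eqref{E:slow}. Otherwise we are in the situation of the previous subsection, whose notation we keep. Suppose that $\xi\perp\Pi^{G_v}$.

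We first construct a vector which is almost invariant in the direction of $G^v$. Let $\nu$ be a symmetric compactly supported probability measure on $G^v$ which is bi-invariant under $J\cap G^v$. Choose it so that its support contains $e$ and $\lambda^v$ for every $\lambda\in\Sigma$. By \eqref{E:slow} we have $\|\nu^{*l}\xi\|=e^{-o(l)}$, so the ratios $\|\nu^{*(l+1)}\xi\|/\|\nu^{*l}\xi\|$ come arbitrarily close to one. Given $\epsilon>0$, we can therefore choose $l$ so that $\zeta=\nu^{*l}\xi/\|\nu^{*l}\xi\|$ satisfies
\[
\|\lambda^v\zeta-\zeta\|\leq\epsilon\qquad(\lambda\in\Sigma).
\]
The map $\zeta$ is bounded, $J$-invariant and orthogonal to $\Pi^{G_v}$. Since $\Gamma$ is cocompact, $\zeta(g)$ is a combination of boundedly many vectors $1_{U_{gg'}}$ with $g'$ in a compact set. Hence $\zeta(g)$ is fixed by a subgroup of $U_g$ whose index is bounded independently of $g$.

Fix $a\in A^+\cap G_v$ with $a\neq e$, and define $\zeta_n\in L^2(O)\otimes L^2(H)$ by $\zeta_n(k)=\zeta(ka^n)$. By mixing, $\|\zeta_n\|\to1$. For the diagonal action of $\Lambda_0$, equivariance gives
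\[
(\lambda\zeta_n)(k)=\lambda\zeta(\lambda_v^{-1}ka^n)=\zeta(ka^n\lambda^v).
\]
Restriction to $O$ is a bounded operator on the vectors of $\Pi$ fixed by any given open subgroup of $G^v$. It follows that $\|\lambda\zeta_n-\zeta_n\|\leq C\epsilon$ for $\lambda\in\Sigma$, where $C$ is independent of $\epsilon$ and $n$.

By \eqref{E:sublinear} there are numbers $R_n=e^{o(n)}$ such that, for all $k\in O$ outside a set of measure $o(1)$, the $U$-orbit of $\zeta_n(k)$ has at most $R_n$ elements. Decompose $L^2(O)\otimes L^2(H)$ into irreducible representations $\sigma\otimes\rho$ of $O\times U$. The part of $\zeta_n$ with $\dim\rho>R_n$ has norm $o(1)$. By Lemma \ref{L:tensor}(ii), the part with $\dim\rho\leq R_n$ and $\dim\sigma\geq4R_n$ has norm at most $C\epsilon$. So if $\epsilon$ is small and $n$ is large, the part with $\dim\sigma<4R_n$ has norm at least $\frac12$.

By Lemma \ref{L:tensor}(i), this last part is right invariant under $O_n=J_{j_n}\cap G_v$ for some $j_n=o(n)$. Hence the projection of $a^n\zeta$ to the $O_n$-invariant vectors of $\Pi$ has norm bounded below. The square of this norm is
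\[
\int_{O_n}\langle a^{-n}ua^n\zeta,\zeta\rangle\,du .
\]
For a fixed compact subset of $G_v$, the proportion of $u\in O_n$ for which $a^{-n}ua^n$ lies in it is $O(e^{Cj_n-n\delta(a)})$, which tends to zero. By the Howe--Moore theorem the integral tends to zero. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:unbounded}]
Take $v$ as in Proposition \ref{P:invariant}. Let $\varphi\in\Pi^{G_v}$ be fixed by an open subgroup. Then $\|\varphi(g)\|$ is constant, since $\Gamma$ is dense in $G^v$. So $\varphi\mapsto\varphi(e)$ extends to a $\Gamma$-equivariant isometry $\mathrm{ev}:\Pi^{G_v}\to L^2(H)$, whose image contains all the values $\varphi(g)$.

If $1_U$ were orthogonal to this image, then so would be every $1_{U_g}$, and $\xi$ would be orthogonal to $\Pi^{G_v}$. Hence $\mathrm{ev}^*1_U$ is a nonzero $\Lambda$-invariant vector in a unitary representation of $G$. Since $\Lambda$ is unbounded in every factor, the Howe--Moore theorem shows that it is $G$-invariant. Its image is a nonzero $\Gamma$-invariant vector $f\in L^2(H)$.

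The function $y\mapsto|\langle f(y^{-1}\cdot),f\rangle|$ on $H$ is continuous, vanishes at infinity, and is invariant under conjugation. So $H$ has a relatively compact neighborhood of the identity which is invariant under conjugation. This neighborhood contains all conjugates of an open subgroup of $U$, and it meets only finitely many cosets of $U$. Therefore the indices $[\Lambda:\Lambda\cap\gamma\Lambda\gamma^{-1}]$ are bounded.

By the theorem of Schlichting and Bergman--Lenstra \cite{Sch80}, \cite{BL89}, a subgroup with this property is commensurable with a normal subgroup. That normal subgroup is infinite, so it has finite index in $\Gamma$.
\end{proof}

\section{Lattices as Commensurators}\label{S:comm}

\begin{theorem}\label{T:comm}
In case \emph{(NF)}, let $S=\{v,w\}$ and let $\Lambda<_c\Gamma$ be infinite and bounded in $G_v$. Then $\Lambda$ is commensurable with $\bG(\cO_{\{w\}})$.
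\end{theorem}

Let $\widetilde H$ be the closure of $\Gamma$ in $(\rpf{\Gamma}{\Lambda})\times G_v$, and let $\widetilde U$ be the closure of $\Lambda$. Then $\widetilde U$ is compact and open, and $\Gamma\cap\widetilde U=\Lambda$. By Lemma \ref{L:basic}(iii) the projection $\widetilde H\to G_v$ is open. It has dense image, so it is onto.

Let $\widetilde M$ be the kernel of this projection and let $R$ be the locally elliptic radical of $\widetilde M$. Put $H=\widetilde H/R$ and $M=\widetilde M/R$, and let $U$ be the image of $\widetilde U$. We obtain an open surjection $\pi:H\to G_v$ whose kernel $M$ has trivial locally elliptic radical.

\begin{proposition}\label{P:split}
The centralizer $H_1$ of $M$ in $H$ satisfies $\pi(H_1)=G_v$.
\end{proposition}
\begin{proof}
Apply Theorem \ref{T:Q} to $H$, $U$ and an element $a\in A^+\cap G_v$ with $a\neq e$. Since $G_w\subseteq P$, we may regard $Q$ as a measurable map on $G_v$. Consider the identity
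\[
Q(\pi(y)g)=yQ(g)y^{-1}\qquad\text{for almost every }g\in G_v .
\]
It holds for $y\in\Gamma$. Both sides are continuous in $y$ for local convergence in measure, so by density it holds for every $y\in H$. Applying it to a countable dense subset of $M$ shows that $M$ normalizes $Q(g)$ for almost every $g$.

For such $g$, the group $Q(g)\cap M$ is closed, locally elliptic and normal in $M$, so it is trivial. Hence $Q(g)$ commutes with $M$, and $\pi$ is injective on $Q(g)$.

The group $\pi(H_1)$ is normal in $G_v$. If it were proper it would be finite, and the groups $Q(g)$ would have bounded order. Then $b_{Q(g)}(U_g,U_{ga^n})$ would be bounded, although its integral is $n\ell(a)$. So we would have $\ell(a)=0$.

On the other hand, since $\Gamma$ is cocompact, $\pi(U_g)$ is commensurable with $g_v(J\cap G_v)g_v^{-1}$ with bounded indices. Thus
\[
d(g,ga^n)\geq I(\pi(U_g),\pi(U_{ga^n}))\geq n\delta(a)-C,
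\]
and $\ell(a)>0$. Therefore $\pi(H_1)=G_v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:comm}]
The group $H_1$ is closed and normal, so the preimage $\Lambda^*$ of $UH_1$ in $\Gamma$ is commensurated. It is unbounded in $G_w$, because it contains $\Lambda$. It is dense in the open subgroup $UH_1$, so by Proposition \ref{P:split} it is also unbounded in $G_v$. By Theorem \ref{T:unbounded} it has finite index, and hence $H/H_1$ is compact.

Let $Z=M\cap H_1$ be the center of $M$. Since $H=MH_1$, the quotient $M/Z\cong H/H_1$ is compact. So a compact open subgroup of $M$ has only finitely many conjugates in $M$. Their intersection is compact, open and normal, and therefore trivial. Thus $M$ is discrete, $Z$ has finite index in $M$, and $H_1$ has finite index in $H$. The torsion subgroup of $Z$ is locally elliptic and normal, so $Z$ is torsion-free.

Suppose that $Z$ is nontrivial, and choose a nonzero homomorphism $\phi:Z\to\mathbb R$. The group $\Gamma'=\{\gamma\in\Gamma\cap H_1:\gamma_w\in J\}$ maps isomorphically onto a cocompact lattice in $G_v$. So $\Delta=\Gamma'\times Z$ is a cocompact lattice in $H_1$. Extend $\phi$ to $\Delta$ by making it trivial on $\Gamma'$. Let $\omega:H_1\times H_1/\Delta\to\Delta$ be the cocycle of a relatively compact fundamental domain. Then
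\[
y\longmapsto\int_{H_1/\Delta}\phi(\omega(y,x))\,dx
\]
is a homomorphism $H_1\to\mathbb R$ which agrees with $\phi$ on the central subgroup $Z$. It is bounded on compact sets, so it vanishes on compact open subgroups and is continuous. It is therefore nonzero on the dense subgroup $\Gamma\cap H_1$. This is impossible, since that subgroup has finite index in $\Gamma$.

So $M$ is finite. Then $\widetilde M$ is locally elliptic, and so is the open subgroup $\widetilde M\widetilde U$. Its dense subgroup
\[
\Gamma\cap\widetilde M\widetilde U=\{\gamma\in\Gamma:\gamma_v\in\pi(U)\}
\]
is commensurable with $\bG(\cO_{\{w\}})$. This is a cocompact lattice in $G_w$, so it is finitely generated. Hence $\widetilde M\widetilde U$ is compactly generated, and therefore compact. It follows that $\Lambda=\Gamma\cap\widetilde U$ has finite index in $\Gamma\cap\widetilde M\widetilde U$.
\end{proof}

\section{Commensurated Subgroups of Arithmetic Groups}\label{S:final}

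We now drop the extra assumptions on $S$ made in Section \ref{S:setup}.

\begin{theorem}\label{T:main}
Let $\bG$ be an absolutely almost simple simply connected group over a global field $K$. Let $S$ be a set of non-archimedean places with $\sum_{v\in S}\mathrm{rank}_{K_v}\bG\geq2$, and assume \emph{(NF)} or \emph{(FF)}. Let $\Gamma<\bG(K)$ be commensurable with $\bG(\cO_S)$.

Then every $\Lambda<_c\Gamma$ is either finite or commensurable with $\bG(\cO_T)$ for some $T\subseteq S$.
\end{theorem}
\begin{proof}
There are only finitely many places where $\bG$ is anisotropic. Removing them from $S$ does not change the commensurability class of $\bG(\cO_S)$, so we remove them. For $T\subseteq S$ put $\Gamma_T=\Gamma\cap\bG(\cO_T)$. Assume that $\Lambda$ is infinite.

Suppose first that $S$ is finite. Let $T$ be the set of $v\in S$ for which $\Lambda$ is unbounded in $G_v$. It is nonempty, because $\Gamma$ is discrete in $G$. After passing to a finite index subgroup we may assume that $\Lambda<\Gamma_T$. If the total rank at the places of $T$ is at least two, apply Theorem \ref{T:unbounded} to $\Gamma_T$. Otherwise $T$ is a single place of rank one, and we are in case (NF). Choose $v\in S\setminus T$ and apply Theorem \ref{T:comm} to $\Gamma_{T\cup\{v\}}$.

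Now let $S$ be infinite. As in Lemma \ref{L:basic}(i), $\Lambda$ is Zariski dense. Torsion elements of $\bG(K)$ have bounded order, so $\Lambda$ contains an element of infinite order. Hence $\Lambda\cap\Gamma_{S_0}$ is infinite for some finite $S_0\subseteq S$ of total rank at least two. By the finite case, $\Lambda$ contains a finite index subgroup of $\Gamma_{\{v\}}$ for some $v\in S$.

Let $O$ and $O_0$ be the closures of $\Lambda$ and $\Lambda\cap\Gamma_{\{v\}}$ in the restricted product of the groups $G_w$, $w\in S\setminus\{v\}$. By strong approximation $O_0$ is compact and open. So $\Gamma\cap O=\Lambda(\Gamma\cap O_0)$, and $\Gamma\cap O_0$ is commensurable with $\Gamma_{\{v\}}$. Hence $\Lambda$ has finite index in $\Gamma\cap O$.

The projection of $O$ to $G_w$ is open, so it is either compact or all of $G_w$. In the second case $O\cap G_w$ is open and normal in $G_w$, so $O$ contains $G_w$. Let $T'$ be the set of such $w$. For all but finitely many of the remaining $w$, the projection contains the group of integral points, which is a maximal compact subgroup, and so is equal to it. Thus $O$ is the product of a compact group with the restricted product over $T'$. Therefore $\Gamma\cap O$ is commensurable with $\bG(\cO_{T'\cup\{v\}})$.
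\end{proof}

By the arithmeticity theorem \cite{Mar91}, case (NF) covers every irreducible lattice in a semisimple $p$-adic group of rank at least two, up to finite index and finite central kernels. The factors may be defined over different $p$-adic fields.

\begin{corollary}\label{C:simple}
Let $\Gamma$ be a lattice in a simple algebraic group of rank at least two over a non-archimedean local field. Then every commensurated subgroup of $\Gamma$ is finite or has finite index. Every homomorphism from $\Gamma$ to a totally disconnected locally compact group has discrete or relatively compact image.
\end{corollary}
\begin{proof}
By arithmeticity \cite{Mar91}, \cite{Ven88}, a finite index subgroup of $\Gamma$ is isomorphic, up to finite central kernels, to a group as in Theorem \ref{T:main} with $S$ a single place. This gives the first claim. For the second, apply the first to the preimage of a compact open subgroup.
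\end{proof}

\begin{thebibliography}{FMvL24}

\bibitem[BW04]{BW04} U.~Baumgartner and G.~Willis, \emph{Contraction groups and scales of automorphisms of totally disconnected locally compact groups}, Israel J. Math. \textbf{142} (2004).

\bibitem[BL89]{BL89} G.~Bergman and H.~Lenstra, \emph{Subgroups close to normal subgroups}, J. Algebra \textbf{127} (1989).

\bibitem[BFMvL]{BFMvL} N.~Brody, D.~Fisher, M.~Mj and W.~van Limbeek, \emph{Greenberg--Shalom's commensurator hypothesis and applications}, arXiv:2308.07785.

\bibitem[CM18]{CM18} P.-E.~Caprace and N.~Monod, \emph{Future directions in locally compact groups}, arXiv:1801.05187.

\bibitem[Clo03]{Clo03} L.~Clozel, \emph{D\'emonstration de la conjecture $\tau$}, Invent. Math. \textbf{151} (2003).

\bibitem[CH16]{CH16} Y.~Cornulier and P.~de la Harpe, \emph{Metric geometry of locally compact groups}, European Mathematical Society, 2016.

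\bibitem[CHH88]{CHH88} M.~Cowling, U.~Haagerup and R.~Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988).

\bibitem[CP17]{CP17} D.~Creutz and J.~Peterson, \emph{Stabilizers of ergodic actions of lattices and commensurators}, Trans. Amer. Math. Soc. \textbf{369} (2017).

\bibitem[CS14]{CS14} D.~Creutz and Y.~Shalom, \emph{A normal subgroup theorem for commensurators of lattices}, Groups Geom. Dyn. \textbf{8} (2014).

\bibitem[FMvL24]{FMvL24} D.~Fisher, M.~Mj and W.~van Limbeek, \emph{Commensurators of normal subgroups of lattices}, J. \'Ec. polytech. Math. \textbf{11} (2024).

\bibitem[Fur76]{Fur76} H.~Furstenberg, \emph{A note on Borel's density theorem}, Proc. Amer. Math. Soc. \textbf{55} (1976).

\bibitem[GN10]{GN10} A.~Gorodnik and A.~Nevo, \emph{The ergodic theory of lattice subgroups}, Princeton University Press, 2010.

\bibitem[HM79]{HM79} R.~Howe and C.~Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. \textbf{32} (1979).

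\bibitem[KM99]{KM99} D.~Kleinbock and G.~Margulis, \emph{Logarithm laws for flows on homogeneous spaces}, Invent. Math. \textbf{138} (1999).

\bibitem[LBR26]{LBR26} A.~Le Boudec and C.~Reid, \emph{Lattices determined by their commensurator}, arXiv:2604.05123.

\bibitem[LMR00]{LMR00} A.~Lubotzky, S.~Mozes and M.~S.~Raghunathan, \emph{The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. IH\'ES \textbf{91} (2000).

\bibitem[Lyo92]{Lyo92} R.~Lyons, \emph{Random walks, capacity and percolation on trees}, Ann. Probab. \textbf{20} (1992).

\bibitem[MY26]{MY26} S.~Machado and Y.~Yifrach, \emph{Local spectral gap and the Stuck--Zimmer conjecture}, arXiv:2609.39424.

\bibitem[Mar91]{Mar91} G.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Pra82]{Pra82} G.~Prasad, \emph{Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits}, Bull. Soc. Math. France \textbf{110} (1982).

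\bibitem[SG17]{SG17} A.~Salehi Golsefidy, \emph{Super-approximation, I: $\mathfrak p$-adic semisimple case}, Int. Math. Res. Not. (2017).

\bibitem[dlS19]{dlS19} M.~de la Salle, \emph{Strong property $(T)$ for higher rank lattices}, Acta Math. \textbf{223} (2019).

\bibitem[SX91]{SX91} P.~Sarnak and X.~Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. \textbf{64} (1991).

\bibitem[Sch80]{Sch80} G.~Schlichting, \emph{Operationen mit periodischen Stabilisatoren}, Arch. Math. \textbf{34} (1980).

\bibitem[Sha00]{Sha00} Y.~Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. \textbf{141} (2000).

\bibitem[SVW26]{SVW26} Y.~Shalom, T.~N.~Venkataramana and G.~Willis, \emph{The Margulis--Zimmer conjecture for non-uniform arithmetic groups}, arXiv:2607.17078.

\bibitem[SW13]{SW13} Y.~Shalom and G.~Willis, \emph{Commensurated subgroups of arithmetic groups, totally disconnected groups and adelic rigidity}, Geom. Funct. Anal. \textbf{23} (2013).

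\bibitem[Ven87]{Ven87} T.~N.~Venkataramana, \emph{On Zariski dense subgroups of arithmetic groups}, J. Algebra \textbf{108} (1987).

\bibitem[Ven88]{Ven88} T.~N.~Venkataramana, \emph{On superrigidity and arithmeticity of lattices in semisimple groups over local fields of arbitrary characteristic}, Invent. Math. \textbf{92} (1988).

\bibitem[Wil94]{Wil94} G.~Willis, \emph{The structure of totally disconnected, locally compact groups}, Math. Ann. \textbf{300} (1994).

\end{thebibliography}

\end{document}
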